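\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{main}[theorem]{Main Result}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\PG}{\mathsf{PG}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}
\title{Collinear triples determine a cubic hypersurface and its ground field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Manin asked for a reconstruction of a cubic hypersurface, together with its ground field, from the combinatorics of its rational points. We show that one relation is enough, namely collinearity of three distinct points. For a smooth cubic of dimension at least two with a rational point over any infinite field, every injection of the rational points into another cubic which preserves this relation is semi-linear. In characteristic other than $2$ and $3$, the same holds for all geometrically integral cubics that are not cones. We also treat smooth cubics over large finite fields.
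\end{abstract}

\section{Introduction}
Let $V$ be a cubic hypersurface in the projective space $\PG(n,K)$ over a field $K$. The line through two rational points of $V$ usually meets $V$ in exactly one more point, which is again rational. We call the triples obtained in this way \emph{blocks}. They make the set of smooth rational points into an incidence geometry $\Gamma(V)$. By the Fundamental Theorem of Projective Geometry \cite{Art}, the points and lines of $\PG(n,K)$ determine $K$, and all collineations are semi-linear. Chow \cite{Chow} extended this to Grassmannians, and Faure and Fr\"olicher \cite{FF} to maps that are not bijective. For $\Gamma(V)$ such a result is less plausible at first sight, since a block has only three points and carries no trace of $K$. It is indeed false for plane cubic curves, where $\Gamma(V)$ is described by an abelian group.

In \cite[Problem 0.1.1 and \S0.2]{Man10}, Manin poses the problem of recovering $K$ and $V$ from the rational points, equipped with combinatorial data of geometric origin. He also asks that the solution be functorial, so that maps of the combinatorial structures come from field homomorphisms and linear maps. The problem grew out of the Mordell--Weil problem for cubic surfaces \cite{KM}. Manin gives a solution for surfaces under two provisos (see also \cite{Cal}). First, the data comprise the plane sections as well as the collinear triples, and triples on tangent lines are included. Secondly, $V$ must have a rational point whose tangent section has a split node, and another one whose tangent section has a cusp. These two curves provide the multiplicative and the additive group of $K$. As Manin points out, such points may exist only after extending $K$. The Fermat surface over $\Q$, for instance, has no rational point of the second kind.

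We show that both provisos can be removed, in every dimension $n-1\geq 2$. If $V$ is smooth, $K$ is infinite and $V(K)\neq\emptyset$, then $\Gamma(V)$ alone determines $K$, $n$ and $V$. Moreover, every injection of $\Gamma(V)$ into the geometry of an arbitrary cubic, taking blocks to blocks, comes from a field embedding and a linear embedding. Outside characteristics $2$ and $3$ we allow all singular cubics, apart from cones and geometrically reducible ones. It follows that coplanarity is first-order definable from the blocks, and that $\Gamma(V)$ interprets $K$. We do not address the other part of Manin's programme, which is to characterize these geometries by axioms, nor the Mordell--Weil problem.

The proof first finds a configuration of five blocks that recognizes tangent lines. We then use an idea from \cite{Man10}: the planes through two points $x,y$ match the tangent lines at $x$ with those at $y$. Composing these matchings along closed paths gives homologies of the projective space of tangent lines at $x$. They have a common centre, and we recover $K$ as the ring that they generate when acting on a group of transvections. This way of producing a field is classical, see \cite[Chapter II]{Art}, and compare \cite{BT}. The main work is to show that the ring is all of $K$, even if $K$ is far from algebraically closed. For this we use the rational curves obtained from tangent sections and the involutions $y\mapsto x\circ y$, as in the unirationality constructions of Segre, Manin \cite{ManCF} and Koll\'ar \cite{Kol}. Products of these involutions, and their connection with coplanarity, were also studied by Bays, Dobrowolski and Zou \cite{BDZ}, who count blocks in finite subsets of complex cubic surfaces.

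Since we constantly choose points in general position, the proof needs an infinite field. Large finite fields are deduced from the infinite case in Section~\ref{finite}.

\section{Statements of the results}
Let $V$ be defined by a nonzero cubic form $F$ on $W=K^{n+1}$. The points of $\Gamma(V)$ are the smooth $K$-points of $V$. A \emph{block} is a set of three distinct $K$-points whose sum is the intersection cycle of $V$ with a line not contained in $V$. Such points are automatically smooth. Blocks are the strictly collinear triples of \cite[\S3.2]{Man10}.

Let $V'$ be a second cubic hypersurface, defined by a form $F'$ on $W'=K'^{\,n'+1}$. A \emph{morphism} $\Gamma(V)\to\Gamma(V')$ is an injective map on points which takes blocks to blocks. Nothing is required of the other triples. A \emph{semi-linear embedding} of a $K$-vector space in a $K'$-vector space is a map which is semi-linear for some field homomorphism $\sigma:K\to K'$ and takes a basis to linearly independent vectors. In coordinates it reads $v\mapsto Av^\sigma$, where the columns of $A$ are independent.

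\begin{main}\label{main1}
Let $K$ be infinite, let $n\geq 3$, and let $V\subseteq\PG(n,K)$ be a cubic hypersurface with a $K$-point. Suppose that one of the following holds.
\begin{itemize}
\item[$(a)$] $V$ is smooth.
\item[$(b)$] $\operatorname{char}K\notin\{2,3\}$, and $V$ is geometrically integral and not a cone.
\end{itemize}
Let $V'$ be any cubic hypersurface over any field $K'$. Then every morphism $\Gamma(V)\to\Gamma(V')$ is induced by a semi-linear embedding $v\mapsto Av^\sigma$. Here $\sigma$ is unique, $A$ is unique up to a scalar, and $F'(AX)=cF^\sigma(X)$ for some nonzero $c\in K'$.
\end{main}

So the only way to map $\Gamma(V)$ into $\Gamma(V')$ is to extend the field and realize $V$ as a linear section of $V'$. For bijections we obtain the following.

\begin{main}\label{main2}
Suppose that both $(K,V)$ and $(K',V')$ satisfy the hypotheses of Main Result~\ref{main1}. Then $\Gamma(V)\cong\Gamma(V')$ if and only if $K\cong K'$, $n=n'$, and some semi-linear bijection $W\to W'$ carries $V$ to $V'$. Every bijective morphism is induced by such a map. In particular, the automorphism group of $\Gamma(V)$ is the stabilizer of $V$ in $\mathsf{P\Gamma L}(n+1,K)$.
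\end{main}

For example, the rational points of the surface $X_0^3+X_1^3+X_2^3+X_3^3=0$ over $\Q$ admit exactly $24$ injective self-maps preserving blocks, namely the permutations of the coordinates. The model-theoretic consequences are stated in Corollary~\ref{logic}.

\textbf{Notation.} We use the same letter for a point and a vector spanning it, and we write $\<\cdot\>$ for the span. Put $(x|y)=\sum_i y_i\,\partial_iF(x)$. This is quadratic in $x$ and linear in $y$, and
$$F(sx+ty)=s^3F(x)+s^2t\,(x|y)+st^2\,(y|x)+t^3F(y).$$
Two points $x,y$ of $V$ are \emph{opposite} if $(x|y)(y|x)\neq0$. For $K$-points this means that they lie in a block. The third point on their line is
$$x\circ y=(y|x)x-(x|y)y.$$
For a smooth point $x$, the tangent space is $T_x=\ker(x|\cdot)$, and we put $E_x=T_x/x$. The points of $\PP(E_x)$ are the tangent lines at $x$, and we call them \emph{directions}. If a direction $e$ satisfies $(e|x)\neq0$, then the corresponding line meets $V$ twice at $x$ and once at the smooth point
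$$r_x(e)=F(e)x-(e|x)e.$$
If $x$ and $y$ are opposite, then $E_x$ and $E_y$ both map isomorphically onto $W/\<x,y\>$. This defines the \emph{perspectivity}
$$\pi_{xy}:E_x\to E_y,\qquad e\mapsto e-\frac{(y|e)}{(y|x)}\,x,$$
with inverse $\pi_{yx}$. For each plane $\Pi$ through $x$ and $y$, it sends $\Pi\cap T_x$ to $\Pi\cap T_y$. All this notation is used for $V'$ too.

A statement holds for a \emph{generic} point of an irreducible variety if it holds on a nonempty Zariski open subset over the algebraic closure $\overline K$. If it involves a morphism of geometries, then it refers to the $K$-points of that subset. \emph{Almost all} means all but finitely many.

\section{Proofs}
Throughout this section, $V$ is as in Main Result~\ref{main1}, $S$ is its set of smooth $K$-points, and $\varphi:\Gamma(V)\to\Gamma(V')$ is a morphism. We write $x'$ for $\varphi(x)$. If $x,y\in S$ are opposite, then so are $x',y'$, and $(x\circ y)'=x'\circ y'$. Since $\varphi$ has no continuity properties, all generic choices will be made on $V$, never on $V'$.

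\subsection{Generalities}
Call a plane cubic curve over $\overline K$ \emph{admissible} if it is smooth, or irreducible with a node. The first lemma lists all that we need to know about $V$.

\begin{lemma}\label{basic}
The following hold.
\begin{itemize}
\item[\emph{(V1)}] $S$ is Zariski dense in $V$.
\item[\emph{(V2)}] There is no nonzero vector $e$ over $\overline K$ with $(y|e)=0$ for all $y\in V$.
\item[\emph{(V3)}] A generic plane section of $V$ is admissible.
\end{itemize}
\end{lemma}

\begin{proof}
Koll\'ar \cite[Theorems 1 and 2, Proposition 13]{Kol} shows that a cubic hypersurface of dimension at least $2$ with a $K$-point is unirational over $K$ in both cases $(a)$ and $(b)$. As $K$ is infinite, (V1) follows.

For the rest we work over $\overline K$. A quadratic form vanishing on $V$ is zero. So if (V2) fails, we may assume $\partial_0F=0$. In case $(b)$ this makes $V$ a cone. In case $(a)$ with $\operatorname{char}K\neq3$, the other $n$ partial derivatives have a common zero, which is a singular point of $V$ by Euler's identity. In characteristic $3$ we have $F=aX_0^3+G(X_1,\ldots,X_n)$ and $\sum X_i\partial_iG=0$. A regular sequence of quadrics has no linear syzygy, so the $\partial_iG$ have a common nontrivial zero. It lifts to a singular point of $V$ if $a\neq0$, while $V$ is a cone if $a=0$. This proves (V2).

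By Bertini's theorems, a generic plane section is integral, and it is smooth outside the singular locus of $V$. Suppose that it is singular. An integral plane cubic has at most one singular point, so the $(n-2)$-dimensional part of the singular locus of $V$ is a linear space, say $X_0=X_1=0$. Hence $F=G(X_0,X_1)+\sum_{i\geq2}X_iQ_i(X_0,X_1)$. The $n-1\geq2$ forms $Q_i$ are independent by (V2). As we are in case $(b)$, the characteristic is not $2$, and so a generic combination of the $Q_i$ has distinct roots. Thus the singular point of a generic plane section is a node.
\end{proof}

By (V2), for every $a\in S$ a generic point $y$ of $V$ is opposite to $a$, and $y\mapsto a\circ y$ is a birational involution of $V$.

The smooth points of an admissible plane section $C$ form a group, with a flex as zero, in which the triples cut out by lines are those with sum zero. Two smooth points $p,q$ of $C$ are opposite precisely when $p-q$, $2p+q$ and $p+2q$ are nonzero, and then $p\circ q=-p-q$. The group is an elliptic curve or the multiplicative group, so each nonzero integer acts surjectively with finite kernel. In particular, different integral combinations of generic points of $C$ give different points.

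We also need two algebraic facts.

\begin{lemma}\label{ring}
Let $f\in K(t)$ have a simple zero or a simple pole at $t=0$. If a subring $R$ of $K$ contains $f(t)$ and $f(t)^{-1}$ for almost all $t\in K$, then $R=K$.
\end{lemma}

\begin{proof}
We may assume $f=ct\,(1+tp(t))/(1+tq(t))$, with $c\neq0$ and $p,q\in K[t]$. Let $v$ be a nontrivial Krull valuation of $K$. If $t\neq0$ and $v(t)$ is large enough, then $v(f(t))=v(c)+v(t)>0$. There are infinitely many such $t$, so the valuation ring of $v$ does not contain $R$. The integral closure of $R$ in $K$ is the intersection of the valuation rings containing $R$. Hence $K$ is integral over $R$, and so $R$ is a field. It is infinite because $f$ is not constant.

Let $K_1\subseteq K$ be a finite extension of $R$, of degree $k$, containing $c$ and the coefficients of $p$ and $q$. Using a basis of $K_1$ over $R$ that starts with $1$, we view $f$ as a rational map from $R^k$ to $R^k$, defined at $0$. Its differential at $0$ is multiplication by $c$, which has rank $k$. But its last $k-1$ components vanish at almost all points of $R^k$, and hence identically. So $k=1$. Every element of $K$ lies in some such $K_1$, and the lemma follows.
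\end{proof}

\begin{lemma}\label{unique}
Let $L_1,L_2:E\to E'$ be semi-linear embeddings, where $E$ is a $K$-space of finite dimension at least $2$. If they induce the same map on generic points of $\PP(E)$, then they have the same field homomorphism and are proportional.
\end{lemma}

\begin{proof}
Choose a basis $(e_i)$ of generic vectors, so that $L_2e_i=c_iL_1e_i$. For $i\neq j$, comparing the images of $e_i+te_j$ gives $c_j\sigma_2(t)=c_i\sigma_1(t)$ for almost all $t$, and hence for all $t$ by additivity. Taking $t=1$ gives $c_i=c_j$, and then $\sigma_1=\sigma_2$.
\end{proof}

\subsection{Tangent lines and perspectivities}
For three points of a cubic hypersurface we put
$$[x,y,w]=\bigl(w\circ(x\circ y)\bigr)\circ\bigl(y\circ(x\circ w)\bigr).$$
We say that this bracket is \emph{defined} if each of the five compositions is applied to opposite points, and the result differs from $x$. If $x,y,w\in S$ and $[x,y,w]$ is defined, then $[x',y',w']$ is defined and equals $[x,y,w]'$.

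\begin{lemma}\label{bracket}
On any cubic hypersurface, suppose that $[x,y,w]$ is defined. Then $\Pi=\<x,y,w\>$ is a plane, the direction $e=\Pi\cap T_x$ satisfies $(e|x)\neq0$, and $[x,y,w]=r_x(e)$.
\end{lemma}

\begin{proof}
Put $p=w\circ(x\circ y)$, $q=y\circ(x\circ w)$ and $u=p\circ q$. The point $w$ is opposite to $x$ and to $x\circ y$. Also $w\neq y$, for otherwise $p=q=x$. So $w$ is not on the line $\<x,y\>$, and $\Pi$ is a plane. It cuts the hypersurface in a cubic curve $C$, possibly reducible. Each of the triples
$$\{x,y,x\circ y\},\quad\{x,w,x\circ w\},\quad\{p,q,u\},\quad\{w,x\circ y,p\},\quad\{y,x\circ w,q\}$$
consists of smooth points of $C$ and is the divisor of a line. The sum of the first three minus the sum of the last two is the effective Cartier divisor $2(x)+(u)$. This is therefore the divisor of a section of $\mathcal O_C(1)$. Every such section comes from a linear form on $\Pi$, because $H^1(\Pi,\mathcal O(-2))=0$. So some line of $\Pi$ meets $C$ twice at $x$ and once at $u\neq x$, as required.
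\end{proof}

Let $x\in S$ and let $e$ be a direction at $x$ with $(e|x)\neq0$. If $r_x(e)'=r_{x'}(\tilde e)$ for some direction $\tilde e$ at $x'$ with $(\tilde e|x')\neq0$, then we put $\psi_x(e)=\tilde e$. This defines a partial map $\psi_x$ from $\PP(E_x)$ to $\PP(E_{x'})$. It is injective because $\varphi$ is.

A \emph{flag} is a triple $(x,y,\Pi)$ consisting of two opposite points and a plane through them. The flags form an irreducible variety, and so do those with a given first member. With $e=\Pi\cap T_x$, we call the flag \emph{regular} if $(e|x)\neq0$ and if
$$w=y\circ\bigl(x\circ(y\circ r_x(e))\bigr),\qquad [x,y,w],\qquad [y,x,w]$$
are all defined. This is an open condition. A point is \emph{regular} if it is the first member of a regular flag.

\begin{lemma}\label{transport}
\begin{itemize}
\item[$(i)$] The bracket of a generic triple of points of $V$ is defined. A generic flag is regular, and hence so is a generic point.
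\item[$(ii)$] Let $(x,y,\Pi)$ be a regular flag over $K$ and let $e=\Pi\cap T_x$. Then $\psi_x(e)$ and $\psi_y(\pi_{xy}e)$ are defined, and $\psi_y(\pi_{xy}e)=\pi_{x'y'}\psi_x(e)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $(i)$ one example of each suffices, and we take generic points on an admissible section. In its group, the computation of $[x,y,w]$ passes through $-x-y$, $-x-w$, $x+y-w$ and $x-y+w$, and ends at $-2x$. In each composition the three points are different integral combinations, so the bracket is defined.

For a flag we get successively $r_x(e)=-2x$, $2x-y$, $-3x+y$ and $w=3x-2y$. Then $[x,y,w]$ passes through $-x-y$, $-4x+2y$, $-2x+3y$, $4x-3y$ and ends at $-2x$. Likewise $[y,x,w]$ passes through $-x-y$, $-3x+y$, $-2x+3y$, $2x-y$ and ends at $-2y$. Again every composition involves three different points.

For $(ii)$, note that $w\in S$. By Lemma~\ref{bracket} on $V$, the two brackets are $r_x(e)$ and $r_y(\pi_{xy}e)$. Put $\Pi'=\<x',y',w'\>$. By the same lemma on $V'$, we have $\psi_x(e)=\Pi'\cap T_{x'}$ and $\psi_y(\pi_{xy}e)=\Pi'\cap T_{y'}$.
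\end{proof}

Fix a regular point $b\in S$ and vectors $e_0,e_1\in T_b$ such that $b,e_0,e_1$ are independent and $(e_0|b)\neq0$. Then
\begin{equation}\label{gamma0}
\gamma_0(t)=r_b(e_0+te_1)=F(e_0+te_1)\,b-(e_0+te_1|b)\,(e_0+te_1)
\end{equation}
belongs to $S$ for almost all $t\in K$, including $t=0$. Note that $t$ is a quotient of two linear forms evaluated at $\gamma_0(t)$. Moving this curve around gives enough curves for Lemma~\ref{ring}. A dot denotes the derivative with respect to $t$.

\begin{lemma}\label{curves}
Let $w\in S$ and let $\xi$ be a linear form on $W$ that vanishes at $w$ but not on all of $T_w$. Then there is $\gamma\in W[t]$ such that $F(\gamma)=0$, the vector $\gamma(0)$ spans $w$, and $\xi(\dot\gamma(0))\neq0$.
\end{lemma}

\begin{proof}
For $v\in S$, let $D_v\subseteq E_v$ be the set of classes $\dot\gamma(0)$, where $\gamma\in W[t]$, $F(\gamma)=0$ and $\gamma(0)$ spans $v$. This set is closed under scalar multiplication. Let $y\in S$ be opposite to $v$, and put $a=v\circ y$. The curve $(\gamma|a)a-(a|\gamma)\gamma$ lies on $V$ and passes through $y$ at $t=0$. Its derivative there is $-(a|\gamma(0))\dot\gamma(0)$ modulo $\<v,y\>$. Hence $\pi_{vy}D_v\subseteq D_y$.

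The curve \eqref{gamma0} gives a nonzero element of some $D_v$. Any two points of $S$ have a common opposite in $S$, so $D_w$ contains some $\delta\neq0$. For generic $y,z\in S$, it also contains $\delta_1=\pi_{zw}\pi_{yz}\pi_{wy}\delta$. The formula for perspectivities gives
$$\xi(\delta_1)-\xi(\delta)=\frac{(z|w)(w|y)}{(z|y)}\left(\frac{(y|\delta)}{(y|w)}-\frac{(z|\delta)}{(z|w)}\right)\left(\frac{\xi(y)}{(w|y)}-\frac{\xi(z)}{(w|z)}\right).$$
The function $(y|\delta)/(y|w)$ is not constant on $V$, by (V2). Neither is $\xi(y)/(w|y)$, since $V$ lies in no hyperplane. So the right-hand side is nonzero for generic $y,z$, and $\xi$ does not vanish on $D_w$.
\end{proof}

\subsection{Homologies and the ground field}
Let $x\in S$, let $d$ be a direction at $x$ with $(d|x)\neq0$, and put $u=r_x(d)$. We call $d$ \emph{good} if the following conditions hold.
\begin{itemize}
\item[(G1)] The points $x$ and $u$ are regular.
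\item[(G2)] The direction $\psi_x(d)$ is defined.
\item[(G3)] A generic plane through $x$ and $u$ has an admissible section, in whose group $x-u=3x$ has order greater than $9$ (possibly infinite).
\end{itemize}

For generic $x$, a generic direction at $x$ is good. Indeed, the pairs $(x,d)$ form an irreducible variety. Take $x$ generic on an admissible section and $d$ tangent to that section. This gives a pair satisfying the open condition (G3). Since $u=-2x$, it also shows that $(x,d)\mapsto u$ is dominant, which takes care of (G1). Finally, if $x$ is regular, then (G2) holds for generic $d$ by Lemma~\ref{transport}$(ii)$.

We now fix $x$ and a good direction $d$, and write $E=E_x$, $E'=E_{x'}$ and $\psi=\psi_x$. We represent $d$ by the class of a vector $u$. By (G2), the direction $\psi(d)$ is represented by the class $d'$ of a vector $u'$. Since $(u|x)\neq0$, we may identify $E$ with $T_x\cap T_u$.

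For $y$ opposite to $x$ and $u$, put $k_y=\pi_{yu}\pi_{xy}:E_x\to E_u$. For $e\in T_x\cap T_u$ one computes
$$k_y(e)=e+\omega_y(e)\,p,\quad\mbox{where}\quad \omega_y(e)=\frac{(y|e)(x|y)}{(y|x)(u|y)},\quad p=\frac{(u|x)y-(u|y)x}{(x|y)}.$$
The vector $p$ lies in $\<x,u,y\>$ and satisfies $(u|p)=0$ and $(x|p)=(u|x)$. Hence, modulo $u$, it depends only on the plane $\<x,u,y\>$.

Consider the birational map $\rho(y)=u\circ(x\circ y)$. For generic $y$, both $y$ and $z=\rho(y)$ are opposite to $x$ and $u$, and they lie in the same plane through $x$ and $u$. So $h_y=k_z^{-1}k_y\in\mathsf{GL}(E)$ is given by
\begin{equation}\label{hy}
h_y(e)=e+\eta_y(e)\,d,\qquad \eta_y(e)=\frac{\omega_y(e)-\omega_z(e)}{\omega_z(u)}.
\end{equation}
It multiplies $d$ by
$$\mu_y=1+\eta_y(d)=\frac{\omega_y(u)}{\omega_z(u)}.$$

\begin{lemma}\label{family}
Let $O$ be a nonempty open subset of $V$ on which $h_y$ is defined.
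\begin{itemize}
\item[$(i)$] The forms $\eta_y$, with $y\in O(K)$, span the dual space $E^*$.
\item[$(ii)$] The elements $\mu_y^{\pm1}$, with $y\in O(K)$, generate $K$ as a ring.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C$ be the section by a generic plane through $x$ and $u$. In its group, $u=-2x$ and $\rho(y)=y+3x$.

$(i)$ Suppose that all these forms vanish at $e\in T_x\cap T_u$. By (V1) and \eqref{hy}, the rational function $f(y)=\omega_y(e)$ is invariant under $\rho$. Its restriction to $C$ is a quotient of cubic forms, so it has degree at most $9$. By (G3) it is therefore constant.

We evaluate it at $x$, using a local lift of $C$ through the vector $x$. The point $x\circ y$ is spanned by $x-\frac{(x|y)}{(y|x)}y$, and it specializes to $u\neq x$ when $y$ specializes to $x$ along $C$. This forces $(x|y)/(y|x)$ to specialize to $1$. So the constant is $(x|e)/(u|x)=0$. The curves $C$ cover a dense subset of $V$, so $(y|e)=0$ on $V$. Now $e=0$ by (V2).

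$(ii)$ Take the plane over $K$, and let $y_0=-2u=4x$ on $C$. This is a point of $S\cap T_u$, and it determines the plane. So, as the plane varies, $y_0$ runs through a dense subset of an irreducible divisor $D$ of $V$ contained in $T_u$. We choose $y_0$ on no irreducible component of $V\setminus O$ other than $D$.

By (G3), the point $y_0$ is opposite to $x$, the point $x\circ y_0=-5x$ is opposite to $u$, and $\rho(y_0)=7x$ is opposite to both $x$ and $u$. Moreover $(y_0|u)\neq0$, because the tangent line of $C$ at $y_0$ meets $C$ only in $4x$ and $-8x$. Consequently, in
$$\mu_y=\frac{(y|u)(x|y)}{(y|x)\,\omega_{\rho(y)}(u)}\cdot\frac1{(u|y)},$$
the first factor is regular and nonzero at $y_0$.

The form $(u|\cdot)$ vanishes at $y_0$. It does not vanish on $T_{y_0}$, since $u\in T_u\setminus T_{y_0}$. By Lemma~\ref{curves} there is a curve $\gamma$ through $y_0$ such that $\mu_{\gamma(t)}$ has a simple pole at $t=0$. This curve is not contained in $D$. By the choice of $y_0$, we have $\gamma(t)\in O$ for almost all $t$. Now apply Lemma~\ref{ring}.
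\end{proof}

For generic $y\in S$, let $k'_y$ and $h'_y$ be the maps formed in the same way from $x',u',y',z'$. Each perspectivity occurring in $h'_y$ changes a vector by an element of the plane $\<x',u',y'\>$, which contains $z'$. This plane meets $T_{x'}$ in $\<x',u'\>$. Hence
$$h'_y(e)=e+\eta'_y(e)\,d'\qquad(e\in E')$$
for some linear form $\eta'_y$ on $E'$. We put $\mu'_y=1+\eta'_y(d')$, which is nonzero.

For generic $(y,e)\in V\times\PP(E)$, the flags $(x,y,\<x,y,e\>)$ and $(u,y,\<u,y,\pi_{xy}e\>)$ are regular, by (G1). Lemma~\ref{transport} then gives $\psi_u(k_ye)=k'_y\psi(e)$. The map $(y,e)\mapsto(\rho(y),h_ye)$ is birational, so the same identity holds for the image pair. As $k_{\rho(y)}h_y=k_y$, we conclude that
\begin{equation}\label{equi}
\psi(h_ye)=h'_y\psi(e)\qquad\mbox{for generic }(y,e).
\end{equation}
We can now construct the field homomorphism.

\begin{lemma}\label{field}
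There exist a field homomorphism $\sigma:K\to K'$, a nonempty open set $U_d\subseteq\PP(E)$ on which $\psi$ is defined, and, for each vector $e$ representing a $K$-point of $U_d$, a vector $\hat e$ spanning $\psi(e)$, such that the following hold.
\begin{itemize}
\item[$(i)$] If $e$ and $f=e+td$ lie in $U_d$, then $\hat f=\hat e+\sigma(t)d'$.
\item[$(ii)$] There are a basis $(\eta_i)$ of $E^*$ and linear forms $\eta'_i$ on $E'$ with $\eta'_i(\hat e)=\sigma(\eta_i(e))$ for all $i$ and all $e\in U_d$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: a transvection.} By Lemma~\ref{family}$(i)$, we can choose $y_1,y_2\in S$, each satisfying \eqref{equi} for generic $e$, such that $\eta_{y_1}(d)\neq0$ and $\eta_{y_2}$ is not a multiple of $\eta_{y_1}$. Then $h_{y_1}$ and $h_{y_2}$ do not commute. Let $\tau$ be their commutator, and let $\tau'$ be that of $h'_{y_1}$ and $h'_{y_2}$. We have
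$$\tau(e)=e+\lambda(e)d,\qquad\tau'(e)=e+\lambda'(e)d',$$
with $\lambda\neq0$ and $\lambda(d)=\lambda'(d')=0$. For $a\in K$ put $\tau_a(e)=e+a\lambda(e)d$, and define $\tau'_{a'}$ for $a'\in K'$ similarly. Then $h_y\tau_ah_y^{-1}=\tau_{\mu_ya}$, and likewise on $E'$. So \eqref{equi} implies that, for generic $(y,e)$,
\begin{equation}\label{equi2}
\psi(\tau e)=\tau'\psi(e),\qquad \psi(\tau_{\mu_y}e)=\tau'_{\mu'_y}\psi(e).
\end{equation}
Let $\Omega\subseteq V\times\PP(E)$ be a nonempty open set on which \eqref{equi} and \eqref{equi2} hold and $\lambda(e)\neq0$. Let $U$ be its projection to $\PP(E)$. Every $K$-point $e$ of $U$ is moved by $\tau$. Since $\psi$ is injective, $\psi(e)$ is moved by $\tau'$, that is, $\lambda'$ does not vanish on $\psi(e)$.

\textbf{Step 2: the homomorphism.} Let $m$ be a $K$-line of $\PP(E)$ through $d$ that meets $U$, and let $O_m\subseteq V$ be the projection of $\Omega\cap(V\times m)$. The line $m$ is stable under all $h_y$ and $\tau_a$. For $y\in O_m(K)$, the identity \eqref{equi} holds for almost all $e\in m$. Define
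$$M_m=\{(a,a')\in K\times K':\ \psi(\tau_ae)=\tau'_{a'}\psi(e)\mbox{ for almost all }e\in m\}.$$
This is an additive group containing $(1,1)$. By conjugation, it is stable under multiplication by $(\mu_y,\mu'_y)^{\pm1}$ for $y\in O_m(K)$. It contains no pair $(0,a')$ with $a'\neq0$, by the last sentence of Step~1.

Let $O\subseteq O_m$ be open and nonempty. Then $M_m$ contains the subring $A(O)$ of $K\times K'$ generated by the pairs $(\mu_y,\mu'_y)^{\pm1}$ with $y\in O(K)$. The projection to $K$ is injective on $M_m$, and it is surjective on $A(O)$ by Lemma~\ref{family}$(ii)$. So $M_m=A(O)$, and this is the graph of a field homomorphism $\sigma$. For two lines $m,\tilde m$ we may take $O=O_m\cap O_{\tilde m}$. Hence $\sigma$ does not depend on $m$.

\textbf{Step 3: removing the exceptions.} We claim that
\begin{equation}\label{exact}
\psi(\tau_ae)=\tau'_{\sigma(a)}\psi(e)\qquad\mbox{whenever }e,\ \tau_ae\in U.
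\end{equation}
Let $m=\<d,e\>$. For generic $y\in S$, both $(y,e)$ and $(y,\tau_ae)$ lie in $\Omega$. The function $\mu_y$ is not constant, as it has a pole. So we may also assume that $\tau_{\mu_y}e$ is not among the finitely many exceptional points for the pair $(a,\sigma(a))\in M_m$. Then
$$\tau'_{\mu'_y}\psi(\tau_ae)=\psi(\tau_a\tau_{\mu_y}e)=\tau'_{\sigma(a)}\psi(\tau_{\mu_y}e)=\tau'_{\sigma(a)}\tau'_{\mu'_y}\psi(e),$$
which proves the claim.

\textbf{Step 4: the lift.} For $e\in U$, let $\hat e$ be the vector spanning $\psi(e)$ with $\lambda'(\hat e)=\sigma(\lambda(e))$. Then $(i)$ holds on $U$, by \eqref{exact} with $a=t/\lambda(e)$.

Now let $(y,e)\in\Omega$ and suppose $h_ye\in U$. By \eqref{equi} and $(i)$, both $\hat e+\eta'_y(\hat e)d'$ and $\hat e+\sigma(\eta_y(e))d'$ span $\psi(h_ye)$. As $\hat e$ and $d'$ are independent, $\eta'_y(\hat e)=\sigma(\eta_y(e))$. By Lemma~\ref{family}$(i)$, we can choose $K$-points $y$ in the projection of $\Omega$ whose forms $\eta_y$ are a basis of $E^*$. For each of them the last identity holds for generic $e$. Shrinking $U$ accordingly gives $U_d$.
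\end{proof}

\begin{prop}\label{local}
For generic $x\in S$, there is a semi-linear embedding $L_x:E_x\to E_{x'}$ which induces $\psi_x$ on generic directions.
\end{prop}

\begin{proof}
Fix a good direction $d$, and take $\sigma$ and $e\mapsto\hat e$ from Lemma~\ref{field}. Recall that $\dim E=n-1$. Choose independent vectors $d_1,\ldots,d_{n-2}$ representing good directions in $U_d$. Choose $f_0$ outside their span and in $U=U_d\cap U_{d_1}\cap\cdots\cap U_{d_{n-2}}$. For generic $(t_1,\ldots,t_{n-2})$, all vectors $f_i=f_0+t_1d_1+\cdots+t_id_i$ lie in $U$.

By Lemma~\ref{field}$(i)$ for the good direction $d_i$, the point $\psi(f_i)$ lies in the span of $\psi(f_{i-1})$ and $\psi(d_i)$. Using the lifts attached to $d$, write $\hat f_i=\alpha\hat f_{i-1}+\beta\hat d_i$. Applying the forms of Lemma~\ref{field}$(ii)$ for $d$, we find $\alpha=1$ and $\beta=\sigma(t_i)$. Hence
$$\hat f_{n-2}=\hat f_0+\sigma(t_1)\hat d_1+\cdots+\sigma(t_{n-2})\hat d_{n-2}.$$
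The same forms show that $\hat f_0,\hat d_1,\ldots,\hat d_{n-2}$ are independent. So the $\sigma$-semi-linear map with $f_0\mapsto\hat f_0$ and $d_i\mapsto\hat d_i$ is as required.
\end{proof}

\subsection{Proof of Main Result~\ref{main1}}
If $L$ is a semi-linear embedding and $X$ is a subspace, then $LX$ denotes the $K'$-span of the image of $X$. Note that $L(X\cap Y)=LX\cap LY$. We also use the following consequence of Lemma~\ref{bracket}.
\begin{itemize}
\item[$(*)$] If $p,q,w\in S$ and $[p,q,w]$ is defined, then $\<p',q',w'\>$ is the plane spanned by $q'$ and the tangent line $\psi_p(\<p,q,w\>\cap T_p)$.
\end{itemize}
For fixed opposite $p,q$, the map $w\mapsto\<p,q,w\>\cap T_p$ from $V$ to $\PP(E_p)$ is dominant. So a generic $w$ gives a generic direction.

Choose $x\in S$ generic, then $y\in S$ generic, and then $z\in S$ generic. By Lemma~\ref{transport} and Proposition~\ref{local}, we may assume the following.
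\begin{itemize}
\item The maps $L_x$ and $L_y$ exist, and $(x,y,\Pi)$ is regular for a generic plane $\Pi$ through $x$ and $y$.
\item For distinct $p,q\in\{x,y,z\}$, the bracket $[p,q,w]$ is defined for generic $w$.
\item The brackets $[x,y,z]$ and $[y,x,z]$ are defined, and $\psi_p$ agrees with $L_p$ at $\<x,y,z\>\cap T_p$ for $p=x,y$.
\end{itemize}

We first work modulo $x$ and $x'$. Scale $z$ so that $z=y+e$ with $e\in E_x$. By $(*)$, we have $z'=\alpha y'+\beta L_xe$. Here $\alpha\neq0$ because $z'$ is opposite to $x'$, and $\beta\neq0$ because $x',y',z'$ span a plane. Rescale $y'$ and $z'$ so that $\alpha=\beta=1$. Then $L_x$ extends to a semi-linear embedding $M_x:W/x\to W'/x'$ with $M_xy=y'$ and $M_xz=z'$. For generic $w\in S$, we apply $(*)$ to $[x,y,w]$ and $[x,z,w]$ and obtain, still modulo $x$ and $x'$,
$$w'\in M_x\<y,w\>\cap M_x\<z,w\>=\<M_xw\>.$$
In the same way we get $M_y:W/y\to W'/y'$, which sends $x$ to a multiple of $x'$ and induces $\varphi$ modulo $y'$ on generic points.

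Both $M_x$ and $M_y$ induce semi-linear embeddings $W/\<x,y\>\to W'/\<x',y'\>$. Under the natural identifications these are $L_x$ and $L_y$, so by Lemma~\ref{transport}$(ii)$ they induce the same map on generic points. By Lemma~\ref{unique}, they are equal after rescaling $M_y$. Now $W'$ is the fibre product of $W'/x'$ and $W'/y'$ over $W'/\<x',y'\>$. Hence there is a semi-linear map $L:W\to W'$ inducing both $M_x$ and $M_y$. It sends $x$ to a nonzero multiple of $x'$, so it is a semi-linear embedding. For generic $w\in S$,
$$w'\in\<x',Lw\>\cap\<y',Lw\>=\<Lw\>.$$

Next let $w\in S$ be arbitrary. For generic $v\in S$, the map $L$ induces $\varphi$ at both $v$ and $w\circ v$. So $w'$ lies on the line $L\<w,v\>$. Using two different lines $\<w,v\>$, we get $w'=\<Lw\>$. Thus $L$ induces $\varphi$ on all of $S$.

Write $Lv=Av^\sigma$. The form $F'(AX)$ vanishes on $S^\sigma$, which is dense in the geometrically integral hypersurface $F^\sigma=0$. So $F'(AX)=cF^\sigma(X)$. The image of a block spans a line not contained in $V'$, and hence $c\neq0$.

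Finally, any two semi-linear embeddings inducing $\varphi$ both induce $\psi_x$ on generic directions at $x$. By Lemma~\ref{unique} they have the same $\sigma$. They are then proportional, because $S$ contains a projective frame. This proves Main Result~\ref{main1}.

\begin{rem}
The hypotheses $(a)$ and $(b)$ entered only through Lemma~\ref{basic}. So Main Result~\ref{main1} also holds for those singular cubics in characteristic $2$ or $3$ that satisfy (V1), (V2) and (V3).
\end{rem}

\subsection{Proof of Main Result~\ref{main2}}
A semi-linear bijection carrying $V$ to $V'$ clearly induces an isomorphism of geometries. Conversely, let $\varphi$ be a bijective morphism, induced by $v\mapsto Av^\sigma$. The points of $\Gamma(V')$ span $W'$ by (V1), so $A$ is invertible and $n=n'$. After a change of coordinates, $A=1$ and $F'=F^\sigma$.

For almost all $t\in K'$, the point $\gamma_0^\sigma(t)$ obtained from \eqref{gamma0} is a smooth point of $V'$. As $\varphi$ is surjective, it is rational over $\sigma(K)$. Since $t$ is a quotient of two linear forms over $\sigma(K)$ evaluated at this point, $t\in\sigma(K)$. A subfield with finite complement in an infinite field is the whole field, so $\sigma$ is surjective. This proves Main Result~\ref{main2}.

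As a consequence, the reconstruction can be carried out by first-order formulas. We view $\Gamma(V)$ as a structure with one ternary relation.

\begin{cor}\label{logic}
Let $V$ be as in Main Result~\ref{main1}.
\begin{itemize}
\item[$(i)$] For every $k$, linear dependence of $k$ points is definable in $\Gamma(V)$ without parameters. In particular, so is coplanarity.
\item[$(ii)$] With finitely many parameters, $\Gamma(V)$ interprets the field $K$, together with the coordinates of its points in a projective frame.
\item[$(iii)$] If $K$ is a number field, then the first-order theory of $\Gamma(V)$ is undecidable.
\end{itemize}
\end{cor}

\begin{proof}
Call a relation on points \emph{projective} if it is given by a parameter-free formula of the language of rings which, over every field, is invariant under rescaling the vectors and under $\mathsf{GL}_{n+1}$. We show that every projective relation $R$ is definable in $\Gamma(V)$.

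Let $K_1,K_2$ be elementary extensions of $K$. Take tuples in $\Gamma(V_{K_1})$ and $\Gamma(V_{K_2})$ that satisfy the same formulas. By the Keisler--Shelah theorem \cite[Theorem 6.1.15]{CK}, the two geometries, with these tuples named, have isomorphic ultrapowers. These ultrapowers are the geometries of $V$ over ultrapowers of $K_1$ and $K_2$. The isomorphism is semi-linear by Main Result~\ref{main2}, so $R$ holds for both tuples or for neither. By compactness, $R$ is equivalent to a formula in the block relation. This gives $(i)$.

For $(ii)$, use the notation of \eqref{gamma0} and choose $y\in S$ opposite to $b$. Almost all planes of the pencil through $\<b,y\>$ in $\<b,y,e_0,e_1\>$ contain a point of $S$ outside $\<b,y\>$. Fix three such points in different planes. For any further such point $w$, the cross ratio of the four planes is an element $t(w)$ of $K\cup\{\infty\}$, and almost all values occur. So every element of $K$ has the form $t(w_1)+t(w_2)$. Equality, addition and multiplication of these sums are projective relations in the points involved. So is the statement that such a sum is a given ratio of coordinates of a point, with respect to a frame chosen in $S$. This proves $(ii)$.

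Finally, the ring $\mathbb Z$ is definable in every number field \cite{Rob}, and a structure that interprets $\mathbb Z$ with parameters has an undecidable theory. This gives $(iii)$.
\end{proof}

\section{The finite case}\label{finite}
Manin's problem also includes finite fields of sufficiently large order. For smooth cubics this case follows from our Main Results, although the argument gives no explicit bound.

\begin{theorem}
For every $N$ there is a number $q_0$ with the following property. Let $V\subseteq\PG(n,q)$ be a smooth cubic hypersurface with $3\leq n\leq N$ and $q\geq q_0$. Let $V'\subseteq\PG(n',K')$ be a cubic hypersurface over any field, with $n'\leq N$. Then every morphism $\Gamma(V)\to\Gamma(V')$ is induced by a semi-linear embedding $v\mapsto Av^\sigma$ with $F'(AX)=cF^\sigma(X)$ and $c\neq0$. If $V'$ is smooth and the morphism is bijective, then $\sigma$ is an isomorphism and $A$ is invertible.
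\end{theorem}

\begin{proof}
Suppose that the first assertion fails. Then there are counterexamples $\varphi_i:\Gamma(V_i)\to\Gamma(V'_i)$ with $q_i\to\infty$ and with constant $n,n'$. Each $V_i$ has a rational point by the Chevalley--Warning theorem, and smoothness is a first-order condition on the coefficients. So a nonprincipal ultraproduct is a morphism $\varphi:\Gamma(V)\to\Gamma(V')$ to which Main Result~\ref{main1} applies. Let it be induced by $v\mapsto Av^\sigma$.

We claim that $\sigma$ is definable, with parameters, in the structure $(K,K',\varphi)$. Choose linear forms $\xi_0,\xi_1$ on $W$ such that $t=\xi_1(\gamma_0(t))/\xi_0(\gamma_0(t))$ for almost all $t$. Since the columns of $A$ are independent, there are linear forms $\xi'_j$ on $W'$ with $\xi'_j(Av^\sigma)=\sigma(\xi_j(v))$. Then
$$\sigma(t)=\frac{\xi'_1(\varphi(\gamma_0(t)))}{\xi'_0(\varphi(\gamma_0(t)))}$$
for almost all $t\in K$, and the remaining values can be named by parameters. This proves the claim.

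Hence a single first-order sentence expresses that, for some values of the parameters, this formula defines a field homomorphism which, with some $A$ and $c$, satisfies the first assertion. By \L o\'s's theorem the sentence holds for some $\varphi_i$, a contradiction.

For the second assertion we take counterexamples with $V'_i$ smooth and $\varphi_i$ bijective. Then $K'$ is infinite and $n'\geq n$ by the above, so Main Result~\ref{main2} applies to $\varphi$. We add to the sentence that $\sigma$ is surjective and $A$ is invertible, and conclude as before.
\end{proof}

\end{document}
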